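\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{The conformal dimension of planar Brownian motion is two}
\author{Claude}
\date{Autonomous unpublished manuscript}

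\begin{document}

\begin{abstract}
We prove that the trace of planar Brownian motion almost surely has conformal dimension two. That is, no quasisymmetry onto any metric space lowers its Hausdorff dimension. This settles, for planar Brownian motion, the question of Binder, Hakobyan and Li on the minimality of random fractals.

The same holds for the graph of planar Brownian motion. Both proofs iterate a discrete modulus estimate through the scales, as Eriksson-Bique did for quasiself-similar spaces. Since a Brownian path is self-similar only in law, we weight the modulus by a potential which records how often the path returns to each square. The lower bound for the weighted modulus comes from planar duality and the symmetry of Gaussian fluctuations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the conformal dimension of planar Brownian motion. We begin with the maps that enter its definition.

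\begin{definition}
Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $f:X\to Y$ of metric spaces is an $\eta$-quasisymmetry if
\[
d(f(x),f(y))\leq \eta\left(\frac{d(x,y)}{d(x,z)}\right)d(f(x),f(z))\qquad\text{whenever } x,y,z\in X,\ x\neq z.
\]
It is a quasisymmetry if this holds for some $\eta$.
\end{definition}

Write $\dim_H$ for Hausdorff dimension. The conformal (Hausdorff) dimension, which goes back to Pansu \cite{Pansu}, is
\[
\dim_{CH}(X)=\inf\{\dim_H(Y): \text{there is a quasisymmetry } f:X\to Y\}.
\]
The space $X$ is called minimal if $\dim_{CH}(X)=\dim_H(X)$.

Binder, Hakobyan and Li \cite[Section 1.2]{BHL} ask, for a given random fractal, whether its conformal dimension is almost surely constant and whether it is minimal. They prove that the graph of one-dimensional Brownian motion is minimal, with dimension $3/2$. Several other models are not minimal. Rossi and Suomala \cite{RS} showed this for fractal percolation. Miller and Tian showed that the Brownian sphere and the Brownian tree, of Hausdorff dimensions $4$ and $2$, have conformal dimensions $2$ and $1$ \cite{MT1,MT2}. In these last two cases the dimension drops all the way to the topological one.

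Let $B$ be a standard Brownian motion in the plane. Its trace $B[0,1]$ is a continuum of zero area, topological dimension $1$ and Hausdorff dimension $2$; see \cite{MP}. As far as we know, only the trivial bounds $1\leq \dim_{CH}(B[0,1])\leq 2$ have been available. Our main theorem shows that the trace is minimal.

\begin{theorem}\label{thm:trace}
Almost surely, $\dim_{CH}(B[0,1])=2$.
\end{theorem}

The quasisymmetries in this statement may depend on the path. They are defined only on the trace, and their targets are arbitrary metric spaces. Since conformal dimension is monotone under inclusion, the theorem passes to other random sets, such as the clusters of the Brownian loop soup of \cite{LW}.

\begin{corollary}\label{cor:soup}
Almost surely, $\dim_{CH}(B[s,t])=2$ for all $0\leq s<t$. For a planar Brownian loop soup of any intensity, almost surely every loop and every cluster of loops has conformal dimension $2$.
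\end{corollary}

The proof also gives the planar counterpart of the theorem of Binder, Hakobyan and Li.

\begin{theorem}\label{thm:graph}
Almost surely, the graph $\{(B_t,t):t\in[0,1]\}\subset\R^3$ has conformal dimension $2$, and so is minimal.
\end{theorem}

We now explain the proof. The classical lower bounds of Pansu and Tyson \cite{Pansu,Tyson} need a rich family of curves. No suitable family is known in the Brownian trace, which for instance contains no line segment \cite{Pemantle}. In \cite{BHL}, curves are replaced by Cantor sets, which are organized by the product structure that local time gives to the one-dimensional graph. We have no such structure at our disposal.

We instead iterate a discrete modulus estimate, as in the work of Eriksson-Bique \cite{EB}. He proved that the conformal Hausdorff dimension of a locally connected quasiself-similar continuum is governed by the discrete moduli of Keith and Laakso \cite{KL}, which involve one scale at a time. His mechanism is a push-down. A piece of a cover is replaced by a rescaled model, the weights multiply, and repetition links a single-scale estimate to covers by sets of unrelated sizes. Our argument is analogous, but we iterate lower bounds where he iterates upper bounds. One step then involves only chains of small squares that meet the set, and these chains need not follow curves in the set.

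A single step is easy. If the path enters a disc a very large number $n$ of times, then it meets every cell of an $N\times N$ grid in that disc, and the discrete $2$-modulus is that of the plane. The difficulty is in repeating the step. The number of visits to a cell has mean about $n$ and fluctuations of order $\sqrt n$. Along a typical nested sequence of cells it behaves like a critical branching process and dies out. We must therefore abandon the cells where it has become too small, and a quasisymmetry may be designed to expand exactly those cells.

To overcome this, we give a cell with about $n+a\sqrt n$ visits the weight $e^{U(a)}$. The function $U$ is concave, very steep near $a=0$, constant for large $a$, and almost linear on the range of one step. If $\xi$ is the field of fluctuations, then one step sees weights of the form $e^{\gamma\xi}$. Planar duality gives
\[
\Mod(e^{\gamma\xi})\,\Mod(e^{-\gamma\xi})\geq1 .
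\]
For large $n$ the field $\xi$ is almost Gaussian, hence almost symmetric. So the weighted modulus is bounded below with probability close to $1/2$ or more, \emph{however large $\gamma$ is}. The steep part of $U$ makes the abandoned cells negligible. Over many steps the weights telescope and cost only a constant.

Several ingredients have precedents. The combination of duality with a sign symmetry is the Keller--Dykhne argument \cite{Keller,Dykhne}, which Biskup, Ding and Goswami \cite{BDG} used for conductances given by the exponential of a Gaussian free field. Counting crossings of nested annuli is the method of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} for thick points. Recursively defined good squares are familiar from fractal percolation \cite{CCD}. What we add is the concave potential, which makes these tools fit with the iteration. The argument is planar, and it says nothing about Brownian motion in three dimensions.

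\subsection{Outline}
Section \ref{sec:notation} fixes notation. Section \ref{sec:moduli} is deterministic. It contains the weighted modulus, the push-down estimate for good squares, and the choice of the potential. In Section \ref{sec:crossings} we show that Brownian motion has good squares of every depth, with probability bounded below. In Section \ref{sec:proof} we restart the construction on short time intervals and prove the results stated above.

\section{Notation and basic properties}\label{sec:notation}

\subsection{Basic terminology}
We identify the plane with $\CC$ and $\R^3$ with $\CC\times\R$. The projection to $\CC$ is $\pi$. The \emph{height} of a subset of $\CC\times \R$ is the diameter of its projection to $\R$. The open disc with center $z$ and radius $r$ is $D(z,r)$, and $cD(z,r)=D(z,cr)$. Squares are closed and parallel to the axes, and $\ell(S)$ is the side length of $S$. We write $\osc_EF=\sup_EF-\inf_EF$, and $\cH^p$ is Hausdorff measure.

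\subsection{Quasisymmetries of continua}
Let $X\subset \CC\times\R$ be a compact connected set with more than one point. By \cite[Theorem 11.3]{Heinonen}, every quasisymmetry $f:X\to Y$ is an $\eta$-quasisymmetry with
\begin{equation}\label{eq:eta}
\eta(t)=L\max\{t^\alpha,t^{1/\alpha}\}
\end{equation}
for some $L\geq 1$ and $\alpha\in(0,1]$. We may take $L$ and $1/\alpha$ to be integers, so countably many functions $\eta$ suffice. For $x\in X$ and $r>0$ put
\[
\Delta(x,r)=\max\{d(f(x),f(y)):y\in X,\ |x-y|\leq r\}.
\]

\begin{lemma}\label{lem:qs}
Let $x,y\in X$, $r>0$ and $0<R\leq\diam(X)/2$.
\begin{enumerate}
\item If $x\neq y$, then $\Delta(x,r)\leq\eta(r/|x-y|)\,d(f(x),f(y))$.
\item $\Delta(x,r)\leq\eta(r/R)\Delta(x,R)$.
\item If $|x-y|\leq\kappa R$, then $\Delta(y,R)\leq2\eta(\kappa+1)\Delta(x,R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the definition of a quasisymmetry. By connectedness some point of $X$ has distance exactly $R$ from $x$, and (1) for this point gives (2). In (3), the triangle inequality gives $\Delta(y,R)\leq2\Delta(x,(\kappa+1)R)$, and we apply (2).
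\end{proof}

\subsection{Cells and children}\label{subsec:cells}
The construction has two parameters, an integer $m\geq1$ and an odd integer $J\geq5$. Put
\[
N=J^m,\qquad \theta=2^{-19}N^{-1}J^{-2}.
\]
Divide a square $S$ into $N^2$ equal squares. These are its \emph{cells}, and their collection is $\cQ(S)$. Divide each cell into $J^2$ equal squares, and call their centers \emph{sites}. The \emph{children} of $S$ are the squares of side $\theta\ell(S)$ centered at the sites. Thus each cell contains $J^2$ children.

Let $\cS_0(S)=\{S\}$, and let $\cS_{k+1}(S)$ consist of the children of the squares in $\cS_k(S)$. Then $\cS_k(S)$ has $(NJ)^{2k}$ members, each of side $\theta^k\ell(S)$. Since distinct sites of $S$ are at least $\ell(S)/(NJ)$ apart,
\begin{equation}\label{eq:separation}
\operatorname{dist}(S',S'')\geq3\theta^k\ell(S)\qquad\text{for distinct }S',S''\in\cS_k(S).
\end{equation}

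\section{Weighted discrete moduli}\label{sec:moduli}

\subsection{Definition and duality}
A \emph{chain} is a sequence of distinct cells of $S$ in which consecutive cells intersect. It is \emph{horizontal} if it runs from the left column to the right column, and \emph{vertical} if it runs from the bottom row to the top row. A function $\rho:\cQ(S)\to[0,\infty)$ is \emph{admissible} if its sum is at least $1$ on every horizontal chain and on every vertical chain. For a weight $w:\cQ(S)\to[0,\infty)$ define
\[
\Mod(w)=\inf\Big\{\sum_{Q\in\cQ(S)}\rho(Q)^2w(Q):\rho\text{ is admissible}\Big\}.
\]
This quantity is increasing and $1$-homogeneous in $w$. Hence it is continuous on the set of positive weights.

The next lemma is a form of the discrete length--area inequality; compare \cite{Kinneberg}. We include its proof.

\begin{lemma}\label{lem:duality}
For every positive weight $w$ we have $\Mod(w)\Mod(1/w)\geq1$.
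\end{lemma}
\begin{proof}
Let $\rho$ and $\rho'$ be admissible. Let $v(Q)$ be the least sum of $\rho$ over a chain from the left column to $Q$, with both ends included. For $t\in(0,1)$ let
\[
\mathcal A_t=\{Q:v(Q)-\rho(Q)<t\leq v(Q)\}.
\]
The last cell of a horizontal chain has $v\geq1$, and the first cell of that chain with $v\geq t$ belongs to $\mathcal A_t$. So $\mathcal A_t$ meets every horizontal chain. By planar duality for the square grid, $\mathcal A_t$ contains a vertical chain, and so $\sum_{Q\in\mathcal A_t}\rho'(Q)\geq1$. Integrating in $t$ and using the Cauchy--Schwarz inequality, we get
\[
1\leq\sum_Q\rho(Q)\rho'(Q)\leq\Big(\sum_Q\rho(Q)^2w(Q)\Big)^{1/2}\Big(\sum_Q\rho'(Q)^2/w(Q)\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Good squares and the push-down}
A \emph{potential} is a nondecreasing function $W:\{0,\dots,H\}\to(0,\infty)$, where $H\in\N$. For now it is arbitrary.

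\begin{definition}\label{def:good}
Let $K\subset\CC$ be compact, $S$ a square and $a\in\{0,\dots,H\}$. The pair $(S,a)$ is \emph{$0$-good for $K$} if $S$ meets $K$. It is \emph{$(k+1)$-good for $K$} if every cell of $S$ meets $K$, and there is a set $\cC\subset\cQ(S)$, with a child $S_Q\subset Q$ and a number $a_Q\in\{0,\dots,H\}$ for each $Q\in\cC$, such that every $(S_Q,a_Q)$ is $k$-good for $K$ and
\begin{equation}\label{eq:good}
\sum_{Q\in\cC}\rho(Q)^2W(a_Q)\geq\frac{W(a)}8\qquad\text{for every admissible }\rho.
\end{equation}
\end{definition}

Goodness is invariant under translations and dilations, and it persists when $K$ is enlarged. For given $k$, it depends only on which of finitely many squares meet $K$. The definition does not mention any quasisymmetry. The next proposition shows that it constrains all of them.

\begin{proposition}\label{prop:pushdown}
Let $\eta$ be as in \eqref{eq:eta}, let $p\in(1,2)$, and let $m$ satisfy $m\alpha(2-p)\geq1+4/\alpha$. The following holds if $J$ is large enough in terms of $L$ and $\alpha$, for every potential $W$ and every $k\geq0$.

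Let $X\subset\CC\times\R$ be compact and connected, and let $f:X\to Y$ be an $\eta$-quasisymmetry. Let $S$ be a square with $\ell(S)\leq\diam(X)/2$, and let $X'\subset X$ be compact with height at most $\theta^k\ell(S)$. For each square $P$ that meets $\pi(X')$, choose $x_P\in X'$ with $\pi(x_P)\in P$, and put $\Delta(P)=\Delta(x_P,\ell(P))$. If $(S,a)$ is $k$-good for $\pi(X')$, then
\[
W(H)\sum_{\substack{S'\in\cS_k(S)\\ S'\cap\pi(X')\neq\emptyset}}\Delta(S')^p\geq2^kW(a)\Delta(S)^p.
\]
\end{proposition}
\begin{proof}
We use induction on $k$. The case $k=0$ is trivial. Let $k\geq1$, and take $\cC$, $S_Q$ and $a_Q$ from Definition \ref{def:good}. The induction hypothesis applies to each $(S_Q,a_Q)$ with the same set $X'$, and the collections $\cS_{k-1}(S_Q)$ are disjoint. So it suffices to prove
\begin{equation}\label{eq:onestep}
\sum_{Q\in\cC}\Delta(S_Q)^pW(a_Q)\geq2\Delta(S)^pW(a).
\end{equation}
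Below, $c$ and $C$ are positive constants that depend only on $L$ and $\alpha$. We use Lemma \ref{lem:qs} repeatedly.

The height of $X'$ is at most the side of a cell. If two cells $Q,Q'$ intersect, then $|x_Q-x_{Q'}|\leq3\ell(Q)$, and so
\[
d(f(x_Q),f(x_{Q'}))\leq\eta(3)\Delta(Q).
\]
If $Q,Q'$ are the ends of a horizontal or vertical chain, then $|x_Q-x_{Q'}|\geq\ell(S)/3$. Since $|x_S-x_Q|\leq2\ell(S)$, we get
\[
\Delta(S)\leq2\eta(3)\Delta(x_Q,\ell(S))\leq2\eta(3)^2d(f(x_Q),f(x_{Q'})).
\]
By the triangle inequality in $Y$, the function $\rho(Q)=2\eta(3)^3\Delta(Q)/\Delta(S)$ is admissible.

For every cell we have $\Delta(Q)\leq\eta(1/N)\Delta(x_Q,\ell(S))\leq2\eta(3)\eta(1/N)\Delta(S)$. Thus $\rho\leq CN^{-\alpha}$, and $\rho^p\geq cN^{\alpha(2-p)}\rho^2$. For $Q\in\cC$ we also have
\[
\Delta(Q)\leq2\eta(3)\Delta(x_{S_Q},\ell(Q))\leq2\eta(3)\eta(2^{19}J^2)\Delta(S_Q)\leq CJ^{2/\alpha}\Delta(S_Q).
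\]
Together with \eqref{eq:good} and the choice of $m$, these estimates give
\[
\sum_{Q\in\cC}\Delta(S_Q)^pW(a_Q)\geq cJ^{-4/\alpha}N^{\alpha(2-p)}\Delta(S)^p\sum_{Q\in\cC}\rho(Q)^2W(a_Q)\geq\frac{cJ}8\Delta(S)^pW(a).
\]
For large $J$ this implies \eqref{eq:onestep}.
\end{proof}

\subsection{Choice of the potential}
Put $A=NJ^2$. This number will bound the fluctuations in one step. The next lemma reduces \eqref{eq:good} to an estimate for exponential weights, which is the form that Lemma \ref{lem:duality} can provide.

\begin{lemma}\label{lem:potential}
There are a potential $W:\{0,\dots,H\}\to(0,\infty)$ and numbers $\gamma_0,\dots,\gamma_H\geq0$, depending only on $m$ and $J$, with the following property. Suppose that $a\in\{0,\dots,H\}$ and $\xi:\cQ(S)\to[-A,A]$ satisfy $\Mod(e^{\gamma_a\xi})>1/2$. Then \eqref{eq:good} holds for
\begin{equation}\label{eq:newlevels}
\cC=\{Q:a+\xi(Q)>-1\},\qquad a_Q=\min\{\lceil a+\xi(Q)\rceil,H\}.
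\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma=\log(4N^2)$, and take an integer $H\geq A+\gamma A^2$. Let $U\in C^1(\R)$ be such that $U'=\gamma$ on $(-\infty,A]$, $U'=0$ on $[H,\infty)$, and $U'$ is affine on $[A,H]$. Put $W(a)=e^{U(a)}$ and $\gamma_a=U'(a)$.

The function $U$ is nondecreasing and is constant on $[H,\infty)$, and $U'$ is $A^{-2}$-Lipschitz. For $Q\in\cC$ we therefore have $a_Q\in\{0,\dots,H\}$ and
\[
U(a_Q)\geq U(a+\xi(Q))\geq U(a)+\gamma_a\xi(Q)-\tfrac12.
\]
If $Q\notin\cC$, then $\xi(Q)\leq-1$ and $a\leq A$. In this case $\gamma_a=\gamma$, and $e^{\gamma_a\xi(Q)}\leq1/(4N^2)$.

Let $\rho$ be admissible. Since $\min\{\rho,1\}$ is also admissible, we may assume that $\rho\leq1$. The cells outside $\cC$ then contribute at most $1/4$ to $\sum_Q\rho(Q)^2e^{\gamma_a\xi(Q)}$. Hence
\[
\sum_{Q\in\cC}\rho(Q)^2W(a_Q)\geq e^{-1/2}W(a)\sum_{Q\in\cC}\rho(Q)^2e^{\gamma_a\xi(Q)}\geq e^{-1/2}W(a)\Big(\frac12-\frac14\Big)\geq\frac{W(a)}8.\qedhere
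\]
\end{proof}

From now on, goodness refers to this potential.

\section{Brownian crossings}\label{sec:crossings}

\subsection{Configurations}
Let $D=D(z,r)$. Let $P_D$ be its Poisson kernel, and let $G_D$ be its Green function, normalized to be the occupation density of Brownian motion killed on $\partial D$. Given $x\in\partial(\frac12D)$ and $y\in\partial D$, a \emph{crossing} of $D$ from $x$ to $y$ is a Brownian motion started at $x$, stopped on leaving $D$, and conditioned to leave at $y$. In other words, it is the Doob transform by $P_D(\cdot,y)$. Its expected occupation density is
\[
g_{x,y}(w)=G_D(x,w)\frac{P_D(w,y)}{P_D(x,y)}.
\]
This function is invariant under translations and dilations of all the data. By the explicit formulas in the unit disc, there is an absolute constant $C_0\geq1$ with
\begin{equation}\label{eq:green}
C_0^{-1}\leq g_{x,y}\leq C_0,\qquad|\nabla g_{x,y}|\leq C_0/r\qquad\text{on }\tfrac14D.
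\end{equation}
Harnack's inequality gives $P_D(w,y)\leq9P_D(x,y)$ for $w\in\frac14D$. Consequently, if $T$ is a stopping time at which the path lies in $\frac14D$, then
\begin{equation}\label{eq:harnack}
\PP_{x,y}(T<\tau_D)\leq9\,\PP_x(T<\tau_D).
\end{equation}
Here $\tau_D$ is the exit time, $\PP_{x,y}$ is the law of the crossing, and $\PP_x$ is the law of unconditioned Brownian motion.

A \emph{configuration} in $D$ is a finite list $\bc=((x_i,y_i))_i$ of such pairs of endpoints. Its length is $|\bc|$. We always realize it by independent crossings, and the union of their ranges is its \emph{trace}. Its \emph{density} is
\[
u_\bc=\sum_ig_{x_i,y_i}.
\]

Let $D'$ be a disc with closure in $\frac14D$. Follow a crossing of $D$ until it hits $\partial(\frac12D')$, and record the subpath from that time until it next leaves $D'$. Repeat this until the crossing ends. We do so for each crossing of $\bc$ in turn. The endpoints of the recorded subpaths form a random configuration $\bc(D')$ in $D'$.

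\begin{lemma}\label{lem:markov}
Let $\bc$ be a configuration in $D$.
\begin{enumerate}
\item Let $D_1,\dots,D_j$ be discs with pairwise disjoint closures in $\frac14D$. Given $\bc(D_1),\dots,\bc(D_j)$, the recorded subpaths are independent crossings of these discs with the prescribed endpoints.
\item If $\overline{D'}\subset\frac14D$, then $\EE\,u_{\bc(D')}(w)=u_\bc(w)$ for all $w\in\frac14D'$.
\end{enumerate}
\end{lemma}
\begin{proof}
A crossing of $D$ is a strong Markov process. Start it on $\partial(\frac12D_i)$ and stop it on leaving $D_i$. Its law then has a density with respect to stopped Brownian motion which depends only on the endpoints. Given the endpoints, this subpath is thus a crossing of $D_i$, and it is independent of the past and of the future. The recorded subpaths occupy disjoint time intervals, so we obtain (1) by treating them in order.

For (2) we may assume that $|\bc|=1$. Write $D'=D(z',r')$ and $\Lambda=\log(4r/r')$, and let $\nu=|\bc(D')|$. A Brownian motion started on $\partial D'$ leaves $D(z',2r)\supset D$ before hitting $\partial(\frac12D')$ with probability $(\log2)/\Lambda$. By \eqref{eq:harnack},
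\begin{equation}\label{eq:tail}
\PP(\nu\geq j)\leq9\Big(1-\frac{\log2}\Lambda\Big)^{j-1},\qquad\text{and so}\qquad\EE\,\nu^q\leq C_q\Lambda^q\quad(q\geq1).
\end{equation}
All the time that the crossing spends in $\frac14D'$ belongs to the recorded subpaths. By (1), both $u_\bc$ and $\EE\,u_{\bc(D')}$ are therefore densities of its expected occupation measure on $\frac14D'$. Both are continuous there, by \eqref{eq:green} and \eqref{eq:tail}, so they are equal.
\end{proof}

Part (2) is our reason for working with the density rather than the number of crossings. We need the mean to be preserved up to an error that is small compared with the fluctuations, and for the density it is preserved exactly.

\subsection{Levels and fluctuations}
Let $n$ be a large integer, to be fixed after $m$ and $J$.

\begin{definition}
Let $a\in\R$. A configuration $\bc$ in $D$ \emph{has level $a$} if $u_\bc\geq n+a\sqrt n$ on $J^{-1}D$. It is \emph{reduced} if $|\bc|\leq3C_0n$.
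\end{definition}

A configuration of level $a$ also has every smaller level. Suppose that $|a|\leq\sqrt n/2$. By \eqref{eq:green}, a configuration of level $a$ has length at least $n/(2C_0)$. If it is not reduced, then its first $\lceil2C_0n\rceil$ entries form a reduced configuration of level $a$. We call the passage to this sublist \emph{reduction}. It can only make the trace smaller.

For a configuration $\bc$ in $D$ and a disc $D'$ with closure in $\frac14D$, define the random function
\[
F_{D'}=\frac{u_{\bc(D')}-u_\bc}{\sqrt n}\qquad\text{on }\tfrac14D'.
\]
By Lemma \ref{lem:markov}(2), applied to each crossing, $F_{D'}=n^{-1/2}\sum_iY_i$ with independent centered functions $Y_i$, one for each entry of $\bc$.

\begin{lemma}\label{lem:moments}
Let $\bc$ be reduced, let $D'$ have radius $r'$, and put $\Lambda=\log(4r/r')$. For $q>2$ and $w\in\frac14D'$,
\[
\EE|Y_i(w)|^q\leq C_q\Lambda^q,\qquad\EE|F_{D'}(w)|^q\leq C_q\Lambda^q,\qquad\EE\big(\osc_{J^{-1}D'}F_{D'}\big)^q\leq C_q(\Lambda/J)^q,
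\]
where $C_q$ depends only on $q$.
\end{lemma}
\begin{proof}
Suppose that the $i$-th crossing has $\nu_i$ recorded subpaths. By \eqref{eq:green}, its contribution to $u_{\bc(D')}$ is at most $C_0\nu_i$ on $\frac14D'$, with gradient at most $C_0\nu_i/r'$. In particular we may differentiate under the expectation, so $\nabla Y_i$ is centered. By \eqref{eq:tail}, the $L^q(\PP)$-norms of $Y_i(w)$ and $r'\nabla Y_i(w)$ are at most $C_q\Lambda$.

Independent centered random variables satisfy $\|\sum V_i\|_q\leq C_q(\sum\|V_i\|_q^2)^{1/2}$, by the Marcinkiewicz--Zygmund and Minkowski inequalities. Since $|\bc|\leq3C_0n$, the $L^q(\PP)$-norms of $F_{D'}(w)$ and $r'\nabla F_{D'}(w)$ are at most $C_q\Lambda$. Finally, Morrey's inequality on the disc $E=J^{-1}D'$ states that
\[
(\osc_EF_{D'})^q\leq C_q(r'/J)^q\frac1{\operatorname{area}(E)}\int_E|\nabla F_{D'}|^q.
\]
Taking expectations gives the last bound.
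\end{proof}

Each step will lose a bounded amount of level, through oscillation and rounding. The next lemma lets us recover it.

\begin{lemma}\label{lem:gain}
There is an absolute constant $c_0>0$ such that the following holds when $J$ and $n$ exceed absolute constants. If $\bc$ is a reduced configuration in $D$ of level $a$, where $|a|\leq\sqrt n/2$, then $\bc(2^{-17}D)$ has level $a+2$ with probability at least $c_0$.
\end{lemma}
\begin{proof}
Let $D'=2^{-17}D$, and let $z$ be its center. By \eqref{eq:harnack}, a crossing hits $\partial(\frac12D')$ with probability at most $9\log2/\log2^{18}=1/2$. Its contribution to $u_{\bc(D')}(z)$ thus vanishes with probability at least $1/2$, while its mean is at least $C_0^{-1}$. Hence $\EE\,Y_i(z)^2\geq C_0^{-2}/2$. The third absolute moments of the $Y_i(z)$ are bounded by an absolute constant, and $n/(2C_0)\leq|\bc|\leq3C_0n$. The Berry--Esseen theorem gives an absolute constant $c_0>0$ with $\PP(F_{D'}(z)\geq3)\geq2c_0$ for large $n$.

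By Lemma \ref{lem:moments} with $q=4$, we have $\PP(\osc_{J^{-1}D'}F_{D'}>1)\leq CJ^{-4}\leq c_0$ for large $J$. So with probability at least $c_0$ we have $F_{D'}\geq2$ on $J^{-1}D'$. Since $J^{-1}D'\subset J^{-1}D$, the claim follows.
\end{proof}

\subsection{Existence of good squares}
For $D=D(z,r)$, let $S(D)$ be the square with center $z$ and side $r/J$. It is contained in $J^{-1}D$.

\begin{proposition}\label{prop:good}
Fix $m$. For every sufficiently large odd $J$ there is an $n$ with the following property. Let $k\geq0$ and $a\in\{0,\dots,H\}$, and let $\bc$ be a configuration of level $a$ in a disc $D$. Then $(S(D),a)$ is $k$-good for the trace of $\bc$ with probability at least $1/4$.
\end{proposition}
\begin{proof}
We require $\sqrt n\geq2(H+A+2)$, and we take $J$ and $n$ large enough for Lemma \ref{lem:gain}. After reduction and scaling, we may assume that $\bc$ is reduced and $D$ is the unit disc. Put $S=S(D)$. The \emph{test discs} are the discs of radius $1/(4NJ^2)$ centered at the sites of $S$. They have disjoint closures, and each closure lies in a cell. If $D'$ is a test disc, then $S(2^{-17}D')$ is a child of $S$, by the definition of $\theta$.

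For a test disc $D'$, let $\zeta(D')$ be the value of $F_{D'}$ at its center. For a cell $Q$, let $\xi(Q)$ be the median of the $J^2$ numbers $\zeta(D')$ with $D'\subset Q$. Since $J$ is odd, $\xi$ is a continuous and odd function of the vector $\zeta\in\R^{N^2J^2}$. Let $G$ be the event on which
\begin{enumerate}
\item[i)] $|\zeta(D')|\leq A$ for every test disc $D'$;
\item[ii)] $\osc_{J^{-1}D'}F_{D'}\leq1$ for every test disc $D'$; and
\item[iii)] $\Mod(e^{\gamma_a\xi})>1/2$.
\end{enumerate}
This event is determined by the configurations $\bc(D')$. We first show that $J$ and $n$ can be chosen so that
\begin{equation}\label{eq:G}
\PP(G)\geq1/3\qquad\text{for all such $\bc$ and $a$.}
\end{equation}

Apply Lemma \ref{lem:moments} with $q=2m+3$ and $\Lambda=\log(16J^{m+2})$. There are $J^{2m+2}$ test discs, and $A\geq J$. By Markov's inequality, the probability that i) or ii) fails is at most
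\[
2C_qJ^{2m+2}(\Lambda/J)^q=2C_q\Lambda^q/J.
\]
This bound does not involve $n$. We fix $J$ so large that it is at most $1/15$, and that
\begin{equation}\label{eq:J}
N^2(1-c_0/4)^{J^2/2}\leq1/4.
\end{equation}

Next, we claim that for large $n$ the probability of iii) is at least $2/5$, uniformly in $\bc$ and $a$. If not, there are counterexamples along a sequence $n\to\infty$, and we may assume that they all have the same $a$. The vector $\zeta$ has fixed dimension. It is $n^{-1/2}$ times a sum of at most $3C_0n$ independent centered vectors, whose third absolute moments are bounded by Lemma \ref{lem:moments}. Along a subsequence its covariance matrix converges. By Lyapunov's central limit theorem, $\zeta$ then converges in law to a centered Gaussian vector $\zeta_\infty$, which may be degenerate.

Let $O\subset\R^{N^2J^2}$ be the set of vectors for which iii) holds. It is open. Replacing $\zeta$ by $-\zeta$ replaces $e^{\gamma_a\xi}$ by its reciprocal, so Lemma \ref{lem:duality} gives $O\cup(-O)=\R^{N^2J^2}$. Since $\zeta_\infty$ is symmetric, the portmanteau theorem yields
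\[
\liminf\PP(\zeta\in O)\geq\PP(\zeta_\infty\in O)\geq1/2.
\]
This contradiction proves the claim. We fix $n$ accordingly, and \eqref{eq:G} follows from $2/5-1/15=1/3$.

We now prove the proposition by induction on $k$. Every test disc $D'$ lies in $J^{-1}D$. Hence, on $G$, the configuration $\bc(D')$ has level $a+\zeta(D')-1$. This number exceeds $-\sqrt n$, so $\bc(D')$ is not empty. Thus on $G$ every cell meets the trace of $\bc$. In particular, the case $k=0$ holds.

Assume the statement for $k$. Condition on the configurations $\bc(D')$ in all the test discs, and suppose that $G$ occurs. Define $\cC$ and $a_Q$ by \eqref{eq:newlevels}. By i), iii) and Lemma \ref{lem:potential}, the inequality \eqref{eq:good} holds. It remains to find the children $S_Q$.

Let $Q\in\cC$. At least $J^2/2$ test discs $D'\subset Q$ satisfy $\zeta(D')\geq\xi(Q)$. For each of them, $\bc(D')$ has level $a+\xi(Q)-1\geq a_Q-2$. Reduce it at level $a_Q-2$. By Lemma \ref{lem:markov}(1) and Lemma \ref{lem:gain}, with probability at least $c_0$ it induces a configuration of level $a_Q$ in $2^{-17}D'$. Condition on that configuration as well, and apply Lemma \ref{lem:markov}(1) and the induction hypothesis. Altogether, with probability at least $c_0/4$, the pair $(S(2^{-17}D'),a_Q)$ is $k$-good for the trace of $\bc(D')$. It is then $k$-good for the trace of $\bc$.

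These events depend on the subpaths in different test discs, so they are conditionally independent by Lemma \ref{lem:markov}(1). By \eqref{eq:J}, with conditional probability at least $3/4$ every $Q\in\cC$ contains a suitable child. Therefore $(S,a)$ is $(k+1)$-good with probability at least $\frac13\cdot\frac34=\frac14$.
\end{proof}

\begin{corollary}\label{cor:start}
Let $m$ and $J$ be as in Proposition \ref{prop:good}. There are a square $S_0$ and a number $R_0$ such that, for every $k\geq0$,
\[
\PP\Big((S_0,0)\text{ is $k$-good for }B[0,\tfrac12],\ \text{ and }\ \sup_{t\leq1}|B_t|\leq R_0\Big)\geq\frac18.
\]
\end{corollary}
\begin{proof}
Let $D=D(2,1)$. By recurrence, $B$ makes infinitely many successive passages from $\partial(\frac12D)$ to $\partial D$. Take the first $\lceil C_0n\rceil$ of them, and let $\sigma$ be the time when the last one ends. As in Lemma \ref{lem:markov}(1), they are independent crossings given their endpoints. By \eqref{eq:green}, the endpoints form a configuration of level $0$. So for each $k$, the pair $(S(D),0)$ is $k$-good for $B[0,\sigma]$ with probability at least $1/4$.

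Choose $T$ with $\PP(\sigma>T/2)\leq1/16$, and $R_0$ with $\PP(\sup_{t\leq1}|B_t|>R_0)\leq1/16$. Brownian scaling gives the claim for the image $S_0$ of $S(D)$ under $z\mapsto T^{-1/2}z$.
\end{proof}

\section{The trace and the graph}\label{sec:proof}

Fix $p\in(1,2)$ and a function $\eta$ as in \eqref{eq:eta}. Choose $m$, and then $J$, so that Propositions \ref{prop:pushdown} and \ref{prop:good} both apply. This fixes $\theta$, $H$, $W$, $S_0$ and $R_0$. The only remaining parameter is the depth $k$.

\subsection{Restarting on short time intervals}
A $k$-good square yields a gain of order $2^k$. We spend a polynomial part of this gain on restarting the construction inside short time intervals. This keeps the height of the relevant parts of the graph small, as Proposition \ref{prop:pushdown} requires.

Put $\varepsilon=\theta^k\ell(S_0)$ and $h=\varepsilon^2/k^4$, where $k\geq1$ is so large that $\varepsilon\leq1/2$. For a path $b$ and an interval $I=[t,t+r^2]$ in its domain, define the rescaled path
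\[
b^I(s)=\frac{b(t+r^2s)-b(t)}r,\qquad s\in[0,1].
\]

\begin{definition}\label{def:rich}
A continuous path $b:[0,1]\to\CC$ with $b(0)=0$ is \emph{$0$-rich} if $\sup|b|\leq R_0$ and $(S_0,0)$ is $k$-good for $b[0,\frac12]$. It is \emph{$(j+1)$-rich} if it is $0$-rich and the following hold for every $S'\in\cS_k(S_0)$ whose first hitting time $\tau$ is at most $1/2$:
\begin{enumerate}
\item[i)] $|b(s)-b(\tau)|\leq\varepsilon$ for all $s\in[\tau,\tau+k^2h]$;
\item[ii)] $b^I$ is $j$-rich for at least one of the intervals $I=[\tau+(i-1)h,\tau+ih]$, $i=1,\dots,k^2$.
\end{enumerate}
It is \emph{rich} if it is $j$-rich for every $j$.
\end{definition}

Note that $\tau+k^2h\leq1$. By induction, a $(j+1)$-rich path is $j$-rich. There are only finitely many intervals in ii). So if $b$ is rich, then for each $S'$ as above one of these intervals has $b^I$ rich.

\begin{lemma}\label{lem:rich}
If $k$ is large enough, then almost surely $[0,1]$ contains arbitrarily short intervals $I$ for which $B^I$ is rich.
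\end{lemma}
\begin{proof}
We show by induction that $B|_{[0,1]}$ is $j$-rich with probability at least $1/16$. By Corollary \ref{cor:start}, it is $0$-rich with probability at least $1/8$. Assume the bound for $j$. Fix $S'\in\cS_k(S_0)$, and apply the strong Markov property at its hitting time. Condition i) fails with probability at most $\PP(\sup_{t\leq1}|B_t|>k)\leq4e^{-k^2/4}$. The $k^2$ paths in ii) are independent Brownian motions, so ii) fails with probability at most $(15/16)^{k^2}$. A union bound shows that $B|_{[0,1]}$ is $(j+1)$-rich with probability at least
\[
\frac18-(NJ)^{2k}\Big(4e^{-k^2/4}+(15/16)^{k^2}\Big).
\]
This is at least $1/16$ when $k$ is large, independently of $j$.

It follows that $B|_{[0,1]}$ is rich with probability at least $1/16$. The paths $B^I$ for $I=[2^{-i},2^{1-i}]$, $i\geq1$, are independent Brownian motions. Almost surely, infinitely many of them are rich.
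\end{proof}

\subsection{Estimate for Hausdorff measure}
For $\lambda\in\{0,1\}$ let $Z_t=(B_t,\lambda t)$ and $X=Z[0,1]$. Thus $X$ is the trace if $\lambda=0$ and the graph if $\lambda=1$.

\begin{proposition}\label{prop:measure}
Almost surely, $\cH^p(Y)>0$ for every $\eta$-quasisymmetry $f:X\to Y$.
\end{proposition}
\begin{proof}
We take $k$ large enough for Lemma \ref{lem:rich}, and subject to one more deterministic condition given below. Work on the event of that lemma. Choose $I_0\subset[0,1]$ of length $r_0^2$ such that $B^{I_0}$ is rich,
\[
r_0\leq\varepsilon,\qquad\text{and}\qquad r_0\max\{1,\ell(S_0)\}\leq\diam(X)/2.
\]

We build a tree of intervals with root $I_0$. Suppose that $I=[t,t+r^2]$ is in the tree, so that $B^I$ is rich and $r\leq r_0$. Put
\[
S_I=B_t+rS_0,\qquad X_I=Z[t,t+r^2/2].
\]
Then $(S_I,0)$ is $k$-good for $\pi(X_I)$, and $Z(I)$ lies within distance $(R_0+1)r$ of $Z_t$. For each $S'\in\cS_k(S_I)$ that meets $\pi(X_I)$, Definition \ref{def:rich} provides an interval $I'\subset I$ of length $(\varepsilon r/k^2)^2$ such that $B^{I'}$ is rich and $B(I')$ lies within distance $\varepsilon r$ of $S'$. Choose one such $I'$ for each $S'$, and call these intervals the \emph{successors} of $I$. By \eqref{eq:separation},
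\begin{equation}\label{eq:apart}
\operatorname{dist}(Z(I'),Z(I''))\geq\varepsilon r\qquad\text{for distinct successors }I',I''\text{ of }I.
\end{equation}
In particular, the successors are disjoint.

Now let $f:X\to Y$ be any $\eta$-quasisymmetry, and put $\omega(I)=\Delta(Z_t,r)^p$. We claim that
\begin{equation}\label{eq:super}
\sum_{I'\text{ a successor of }I}\omega(I')\geq\omega(I).
\end{equation}
The height of $Z(I)$ is at most $r^2\leq\varepsilon r=\theta^k\ell(S_I)$. So Proposition \ref{prop:pushdown} applies to $S_I$ and $X_I$. In its notation,
\[
\sum_{S'}\Delta(S')^p\geq2^k\frac{W(0)}{W(H)}\Delta(S_I)^p,
\]
where $S'$ runs over the squares that gave the successors. Lemma \ref{lem:qs} gives
\[
\Delta(Z_t,r)\leq2\eta(R_0+2)\,\eta(1/\ell(S_0))\,\Delta(S_I).
\]
If the successor $I'$ comes from $S'$ and has left endpoint $t'$, then $|Z_{t'}-x_{S'}|\leq4\varepsilon r$. The same lemma gives
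\[
\Delta(S')\leq2\eta(5)\,\eta(k^2)\,\Delta(Z_{t'},\varepsilon r/k^2)=2\eta(5)Lk^{2/\alpha}\omega(I')^{1/p}.
\]
Hence the left side of \eqref{eq:super} is at least $c\,2^kk^{-4/\alpha}\omega(I)$. The constant $c>0$ depends only on $\eta$, $W$, $S_0$ and $R_0$. It does not depend on $k$, on $f$ or on the path. Our last condition on $k$ is $c\,2^kk^{-4/\alpha}\geq1$, and this proves \eqref{eq:super}.

It remains to pass to arbitrary covers of $Y$. Let $E$ be the compact set of times that lie in an interval of each generation of the tree. Define a probability measure $\mu$ on $E$ by dividing the mass of each interval among its successors in proportion to $\omega$. By \eqref{eq:super},
\[
\mu(I)\leq\omega(I)/\omega(I_0)
\]
for every $I$ in the tree. Since $f$ is uniformly continuous, $\omega(I)$ tends to zero with the length of $I$. So $\mu$ has no atoms.

Let $V\subset Y$ be closed, and put $E_V=\{s\in E:f(Z_s)\in V\}$. Suppose that $\mu(E_V)>0$. Then $E_V$ has more than one point, so there is a smallest interval $I=[t,t+r^2]$ in the tree that contains it. Some $s,s'\in E_V$ lie in different successors of $I$. By \eqref{eq:apart} and Lemma \ref{lem:qs},
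\[
\Delta(Z_t,r)\leq2\eta(R_0+2)\Delta(Z_s,r)\leq2\eta(R_0+2)\eta(1/\varepsilon)\,d(f(Z_s),f(Z_{s'})).
\]
Thus $\mu(E_V)\leq\mu(I)\leq C\diam(V)^p$, with $C$ independent of $V$. Every countable cover $\{V_i\}$ of $Y$ by closed sets therefore satisfies $\sum_i\diam(V_i)^p\geq1/C$. This shows that $\cH^p(Y)>0$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:trace} and \ref{thm:graph}]
Almost surely, Proposition \ref{prop:measure} holds simultaneously for all rational $p\in(1,2)$ and all $\eta$ of the form \eqref{eq:eta} with $L,1/\alpha\in\N$. Since $X$ is a continuum, every quasisymmetry $f:X\to Y$ is an $\eta$-quasisymmetry for one of these functions. Hence $\dim_H(Y)\geq2$, and so $\dim_{CH}(X)\geq2$.

Conversely, $Z$ is almost surely H\"older continuous with every exponent less than $1/2$. This gives $\dim_{CH}(X)\leq\dim_H(X)\leq2$.
\end{proof}

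\begin{proof}[Proof of Corollary \ref{cor:soup}]
The restriction of a quasisymmetry is a quasisymmetry onto its image. So a planar set has conformal dimension $2$ as soon as one of its subsets does. By scaling, Theorem \ref{thm:trace} holds simultaneously on all time intervals with rational endpoints, and the first claim follows.

The law of the first half of a Brownian bridge is absolutely continuous with respect to that of Brownian motion. So the trace of a bridge almost surely has conformal dimension $2$. The Brownian loop measure is a mixture of laws of bridges, and a loop soup is a Poisson process whose intensity is a multiple of a restriction of this measure. Thus almost surely every loop has conformal dimension $2$. Every cluster contains a loop, which completes the proof.
\end{proof}

\end{document}
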